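\documentclass[11pt,reqno,a4paper]{amsart}
\usepackage[T1]{fontenc}
\usepackage{lmodern,amssymb,mathtools}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{question}[theorem]{Question}
\newcommand{\R}{\mathbb R}
\newcommand{\Sph}{\mathbb S}
\newcommand{\dd}{\mathrm d}
\newcommand{\cB}{\mathcal B}
\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}
\newcommand{\av}[1]{\langle#1\rangle}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator*{\avg}{avg}

\title[Singular $\sigma_k$-Yamabe metrics]
{The dimension threshold for singular $\sigma_k$-Yamabe metrics}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 53C21; Secondary 35J60, 31B15}

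\begin{document}
\begin{abstract}
Let $1\le k<n/2$. We prove that every closed set $\Lambda\subset\Sph^n$
with at least two points and Hausdorff dimension below an explicit bound
is the singular set of a complete conformal metric of constant positive
$\sigma_k$-curvature. For $k=2$ the optimal bound lies between
$(n-\sqrt n)/2-7$ and $(n-\sqrt n)/2$. For large $k$ and small $k/n$ it is
$n/2-(1+o(1))\sqrt{kn}$. The same bound on a limit set makes the
$\sigma_k$-Yamabe problem solvable on a closed Kleinian manifold.
\end{abstract}
\maketitle

\section{Introduction}
\subsection{Question and main results}
The positive singular Yamabe problem asks for a complete conformal metric
of constant positive scalar curvature on $\Sph^n\setminus\Lambda$, where
$\Lambda$ is closed and $n\ge3$. Schoen and Yau showed that a solution
forces $\dim_{\mathrm H}\Lambda\le(n-2)/2$ \cite{SY}. Solutions were
constructed for finite sets by Schoen \cite{Schoen} and for submanifolds
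by Mazzeo and Pacard \cite{MP96}. Schoen asked whether every closed set
with at least two points and dimension less than $(n-2)/2$ occurs
\cite[Problem~32]{Yau}. Li and Zhang recently proved that it does \cite{LZ}.

Viaclovsky \cite{V} introduced a fully nonlinear family of Yamabe problems.
Let
$$
 A_g=\frac1{n-2}\Bigl(\mathrm{Ric}_g-\frac{R_g}{2(n-1)}\,g\Bigr),\qquad
 \Gamma_k=\{\lambda\in\R^n:\sigma_1(\lambda),\dots,\sigma_k(\lambda)>0\},
$$
where $\sigma_j$ is the $j$th elementary symmetric function. A metric is
\emph{admissible} if the eigenvalues of $g^{-1}A_g$ lie in $\Gamma_k$.
It is a \emph{$\sigma_k$-Yamabe metric} if, in addition, $\sigma_k$ of these
eigenvalues is constant. For $k=1$ this means constant positive scalar
curvature. We always assume $1\le k<n/2$. Schoen's question then takes
the following form.

\begin{question}\label{q}
What is the largest number $d_k(n)$ such that $\Sph^n\setminus\Lambda$
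carries a complete conformal $\sigma_k$-Yamabe metric for every closed
set $\Lambda$ with at least two points and
$\dim_{\mathrm H}\Lambda<d_k(n)$?
\end{question}

Set $a=(n-2)/2$ and $\beta=(n-2k)/(2k)$. Let $D_{n,k}$ be the largest of
the numbers
\begin{equation}\label{eq:D}
 \beta,\qquad \frac n2-\sqrt{(k-1)(n-k+1)}-2k-3,\qquad
 \frac{n-\sqrt n}2-7,
\end{equation}
the third being included only when $k=2$.

\begin{theorem}\label{thm:main}
Let $\Lambda\subset\Sph^n$ be closed, with at least two points and
$\dim_{\mathrm H}\Lambda<D_{n,k}$. Then $\Sph^n\setminus\Lambda$ carries
a smooth complete $\sigma_k$-Yamabe metric conformal to the round metric.
\end{theorem}

Since $D_{n,1}=(n-2)/2$, this contains the existence theorem of
\cite{LZ}. For $k\ge2$ the distance from the threshold to $n/2$ is of
order $\sqrt{kn}$, and this is unavoidable.

\begin{theorem}\label{thm:sharp}
For $n\ge8$,
$$
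 \frac{n-\sqrt n}2-7\le d_2(n)\le\frac{n-\sqrt n}2 .
$$
For $k\ge2$ and $n\ge4k$, with an absolute constant $C$,
$$
 \frac n2-\sqrt{kn}-2k-3\le d_k(n)\le
 \frac n2-(1-Ck^{-2/3})\sqrt{k(n-k)} .
$$
In particular $n/2-d_k(n)\sim\sqrt{kn}$ as $k\to\infty$ and $k/n\to0$.
\end{theorem}

The potential estimate behind these results also applies to closed manifolds.

\begin{theorem}\label{thm:closed}
Let $G$ be a torsion-free convex cocompact group of conformal maps of
$\Sph^n$, with nonempty limit set $\Lambda$. If
$\dim_{\mathrm H}\Lambda<D_{n,k}$, then the closed manifold
$(\Sph^n\setminus\Lambda)/G$ carries a $\sigma_k$-Yamabe metric in its
natural conformal class.
\end{theorem}

The upper bounds of Theorem~\ref{thm:sharp} apply to this problem as
well; see Section~\ref{sec:opt}.

\subsection{The dimension threshold and previous results}
The complement of a round $m$-sphere in $\Sph^n$ is conformal to
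$\mathbb H^{m+1}\times\Sph^{n-m-1}$. The Schouten tensor of this product
has eigenvalues $\frac12\mathbf e_m$, where
\begin{equation}\label{eq:model}
 \mathbf e_m=(\underbrace{-1,\dots,-1}_{m+1},
 \underbrace{1,\dots,1}_{n-m-1}).
\end{equation}
Mazzeo and Pacard studied this model for $\sigma_k$ in \cite{MP03}.
For $k=2$ it is admissible exactly when $m<(n-\sqrt n-2)/2$.
Li, Liu and Ma \cite{LLM} recently showed that the model threshold bounds
the dimension of smooth singular sets. The upper bounds in
Theorem~\ref{thm:sharp} come from the same obstruction, and we include a
short proof for round spheres. For general singular sets Gonz\'alez
proved the necessary condition $\dim_{\mathrm H}\Lambda\le(n-2k)/2$
\cite{Gon}; see also \cite{CHY,GLW}.

Earlier existence results for $k\ge2$ treat special sets. Chang, Han and
Yang classified the radial solutions \cite{CHanY}. Metrics with finitely
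many Delaunay-type ends were glued by Mazzieri and Segatti \cite{MS} and,
for $k=2$, by Silva Santos \cite{SS}. Submanifolds of dimension below
$(n-\sqrt n-2)/2$ were studied for $k=2$ by Gonz\'alez and Mazzieri
\cite{GM} and by Espinal and Gonz\'alez \cite{EG}.
Theorem~\ref{thm:main} shows that, up to a bounded loss in dimension,
this range persists for sets with no regularity at all.

For Kleinian manifolds, Nayatani \cite{Nay} built a metric from the
Patterson--Sullivan measure. Its curvature formula gives admissibility
when $\dim_{\mathrm H}\Lambda<\beta$. This is the first number in
\eqref{eq:D}, and for fixed $k$ it is only about $1/k$ times the optimal
bound when $n$ is large.

We do not determine $d_k(n)$ exactly. The last two numbers in
\eqref{eq:D} exceed $\beta$ only when $n$ is large compared with $k$,
and for fixed $k\ge3$ our upper and lower bounds have different
coefficients of $\sqrt n$.

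\subsection{Proof strategy}
The first step produces a \emph{barrier}: a weakly admissible metric
whose length density near each point of $\Lambda$ exceeds $r^{-\alpha}$,
with $\alpha>1$, along a sequence of scales $r$. A Newtonian potential
has enough growth, but it controls only the trace of the Schouten tensor.
We smooth its logarithm by the viscous Hamilton--Jacobi flow for time $t$.
The trace then gains a quadratic function of all the eigenvalues of the
Hessian. This places the Schouten tensor in $\overline\Gamma_k$, up to an
error that depends on $t$ and changes sign. We superpose the smoothed
metrics over all $t$, with a weight for which the error has nonnegative
mean by an integration by parts. The growth exponent drops by only
$O(\sqrt{k/n})$.

The second step turns a barrier into a complete solution, without gluing.
As in \cite{LZ}, we use a sequence of finite covers of $\Lambda$ and gain
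a fixed length from each. We impose these gains as inequality constraints,
and allow a positive source at the center of a ball only when its
constraint holds with equality. The barrier shows that the sources of a
fine cover have a removable effect. Hence a Leray--Schauder degree does
not change as the constraints are switched on. Finally we shrink the
sources into $\Lambda$.

\subsection{Organization of the paper}
Section~\ref{sec:pot} states the existence criterion and constructs the
barriers. Section~\ref{sec:rem} proves a removability theorem, and
Section~\ref{sec:est} proves two estimates near singular points.
Section~\ref{sec:deg} solves the constrained problem.
Section~\ref{sec:lim} passes to the limit and proves the three theorems.

\section{Barriers and potential estimates}\label{sec:pot}

\subsection{Admissible functions}
For a background metric $g_0$, the Schouten tensor of $e^{2u}g_0$ is
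$$
 A[u]=A_{g_0}-\nabla^2u-Q(\dd u),\qquad
 Q(p)=\tfrac12|p|^2I-p\otimes p,
$$
where $I=g_0$. The background is Euclidean ($A_{g_0}=0$) or round
($A_{g_0}=\frac12I$) unless stated otherwise. Write $S\succeq S'$ if the
eigenvalues of $S-S'$ lie in $\overline\Gamma_k$. The matrices $S\succeq0$
form a closed convex cone containing the nonnegative matrices. On it,
$f=\binom nk^{-1/k}\sigma_k^{1/k}$ is concave, homogeneous of degree one,
monotone for $\succeq$, and at most $\frac1n\tr$. Put $F[u]=f(A[u])$.
A \emph{solution} is a smooth admissible function with
\begin{equation}\label{eq:main}
 F[u]=e^{2u}.
\end{equation}
This equation has the same form in every conformal background.

The vector $(-1-2\beta,1,\dots,1)$ lies on $\partial\Gamma_k$, and
$\beta>0$. Hence, for some $c_0\in(0,1)$,
\begin{equation}\label{eq:Q}
 Q(p)\succeq\beta\,p\otimes p,\qquad Q(p)\succeq c_0|p|^2I,\qquad
 \tr Q(p)=a|p|^2 .
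\end{equation}
Let $\phi=b^{-1}\log\int e^{b\phi_s}\dd\pi(s)$ for a family of functions
$\phi_s$ and a positive measure $\pi$. For $b=0$ this means the average
against a probability measure. Let $\av\cdot$ be the mean for the
probability measure proportional to $e^{b\phi_s(x)}\dd\pi$, and put
$e=\dd\phi_s-\dd\phi$. Then $\av e=0$ and
$\nabla^2\phi=\av{\nabla^2\phi_s}+b\av{e\otimes e}$. Since $Q$ is quadratic,
\begin{equation}\label{eq:super}
 A[\phi]=\av{A[\phi_s]}+\av{Q(e)-b\,e\otimes e}.
\end{equation}
Thus $A[\phi]\succeq\av{A[\phi_s]}$ if $b\le\beta$. In particular $F$ is
concave in $u$. For $b=\beta$ this is the computation underlying \cite{Nay}.

A lower semicontinuous $v$ with values in $(-\infty,\infty]$ is a
\emph{supersolution} if $A[\phi](x)\succeq0$ whenever a $C^2$ function
$\phi$ touches $v$ from below at $x$. Increasing limits of $C^2$ functions
with $A\succeq0$ are supersolutions. If $v$ is a supersolution in a
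Euclidean chart, then \eqref{eq:super}, applied to test functions, shows
that so is
\begin{equation}\label{eq:vL}
 v_L=\beta^{-1}\log\bigl(1+e^{\beta(v-L)}\bigr)\ge\max\{0,v-L\},
 \qquad L\in\R.
\end{equation}

\subsection{Barriers and the existence criterion}
A \emph{barrier} for a closed set $\Lambda$ is a supersolution $v$ near
$\Lambda$, locally bounded off $\Lambda$, with the following property for
some $\alpha>1$: for each $y\in\Lambda$ there are arbitrarily small $r$ with
\begin{equation}\label{eq:barrier}
 v\ge\alpha\log(1/r)\quad\text{on }B(y,r).
\end{equation}
A barrier tends to $+\infty$ at $\Lambda$. Its existence does not depend on
the conformal background, since $\alpha$ may be decreased slightly.

\begin{theorem}\label{thm:criterion}
Let $\Lambda\subset\Sph^n$ be a closed null set with at least two points.
If $\Lambda$ has a barrier, then \eqref{eq:main} has a solution on
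$\Sph^n\setminus\Lambda$ whose metric is complete.
\end{theorem}

The proof occupies Sections~\ref{sec:rem}--\ref{sec:complete}. Barriers
are supplied by the following estimate.

\begin{proposition}\label{prop:pot}
Let $0<d<D_{n,k}$. There are $\alpha>1$ and $C$ with the following property.
For every nonzero finite measure $\mu$ with compact support in $\R^n$,
there is a supersolution $v$ on $\R^n$, locally bounded off the support, with
\begin{equation}\label{eq:growth}
 v(x)\ge\alpha\log(1/r)-C\quad\text{whenever }0<r\le1\text{ and }
 \mu(B(x,r))\ge r^d .
\end{equation}
\end{proposition}

\subsection{Smoothing a Newtonian potential}
For $N\ge1$ put
$$
 U_N(x)=\int(N^{-2}+|x-y|^2)^{-a}\,\dd\mu(y),\qquad u=a^{-1}\log U_N .
$$
The function $U_N$ is superharmonic, so $\tr A[u]\ge0$. The derivatives of
$u$ are bounded. Let $P_t=e^{t\Delta}$, fix $\gamma\ge0$, and define
$$
 w=w_t=-\gamma^{-1}\log P_t(e^{-\gamma u}),\qquad
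 w_t=P_tu\ \text{ if }\gamma=0 .
$$
Then $\partial_tw=\Delta w-\gamma|\nabla w|^2$, and $\nabla w$,
$\nabla^2w$ are bounded uniformly in $t$. Write $H=-\nabla^2w$, with
eigenvalues $\lambda_i$, and set
$$
 q=|\nabla w|^2,\qquad X=-t\,\partial_tw=t(\tr H+\gamma q).
$$

\begin{lemma}\label{lem:gain}
We have $1+2\gamma t\lambda_i>0$ and
\begin{equation}\label{eq:gain}
 \tr H-aq\ge2(a+\gamma)t\sum_i\frac{\lambda_i^2}{1+2\gamma t\lambda_i}.
\end{equation}
\end{lemma}

\begin{proof}
The function $w$ is a superposition of the translates $u(\cdot+z)$ with
$b=-\gamma$. The mean $\av\cdot$ has density proportional to
$\exp(-\gamma u(x+z)-|z|^2/4t)$. The trace of \eqref{eq:super} gives
$\tr H-aq\ge(a+\gamma)\av{|e|^2}$.

Put $\tilde z=z-\av z$. The logarithmic gradient of the density has mean
zero, so it equals $-(\gamma e+\tilde z/2t)$. Integration by parts gives
$$
 \av{(\gamma e+\tilde z/2t)\otimes e}=\av{\nabla^2u},\qquad
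 \av{(\gamma e+\tilde z/2t)\otimes\tilde z}=I .
$$
Since $\nabla^2w=\av{\nabla^2u}-\gamma\av{e\otimes e}$, we obtain
$\av{\tilde z\otimes e}=-2tH$ and
$\av{\tilde z\otimes\tilde z}=2t(I+2\gamma tH)$. The last matrix is
positive definite. In an eigenbasis of $H$, the Cauchy--Schwarz inequality
gives $(2t\lambda_i)^2\le2t(1+2\gamma t\lambda_i)\av{e_i^2}$. Sum over $i$.
\end{proof}

To use \eqref{eq:gain} for general $k$ we need an estimate for the roots of
derivatives of a polynomial. It is a case of the barrier method of Marcus,
Spielman and Srivastava \cite{MSS}; we recall the proof.

\begin{lemma}\label{lem:roots}
If $y_1,\dots,y_n,s>0$ and $\sum_i1/y_i\le1/s$, then
$y-(n-k+1)s(1,\dots,1)\in\overline\Gamma_k$.
\end{lemma}

\begin{proof}
Let $P(z)=\prod_i(z+y_i)$, and let $z_j$ be the largest root of the
real-rooted polynomial $P^{(j)}$. On $(z_j,\infty)$ the function
$g_j=P^{(j)}/P^{(j+1)}$ is the reciprocal of $\sum(z-r)^{-1}$, summed over
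the roots $r$ of $P^{(j)}$. Thus it is positive and concave, and
$g_j(z)\le z-z_j$, strictly if $j\le n-2$. For $j\le n-2$ we also have
$g_j'=1-g_j/g_{j+1}$.

We claim that $-js>z_j$ and $g_j(-js)\ge s$ for $0\le j\le n-k$. This holds
for $j=0$. If it holds for some $j<n-k$, then $z=-(j+1)s$ satisfies
$z>z_j\ge z_{j+1}$, and
$$
 s\le g_j(z+s)\le g_j(z)+s-s\,g_j(z)/g_{j+1}(z).
$$
Hence $g_{j+1}(z)\ge s$, which proves the claim. It follows that
$z_{n-j}\le z_{n-k}\le-(n-k+1)s$ for $1\le j\le k$. Finally,
$P^{(n-j)}(z)$ is a positive multiple of $\sigma_j(y_1+z,\dots,y_n+z)$.
\end{proof}

\begin{lemma}\label{lem:cone}
Suppose that $\beta\le d<D_{n,k}$. There are $\gamma\ge0$ and
$\theta,X_0>0$, and a number $c\in\R$, depending only on $n,k,d$, such that
\begin{gather}
 A[\theta w_t]\succeq c\,t^{-1}(X-X_0)\,I\quad\text{for all }x,t,
 \label{eq:cone}\\
 \alpha:=\theta(2-d/a-2X_0)-2/\beta>1.\label{eq:alpha}
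\end{gather}
\end{lemma}

\begin{proof}
Here $k\ge2$. We always have
$A[\theta w]\succeq\theta H-\frac12\theta^2qI$. It suffices to bound the
right side below by $t^{-1}\varphi(X)I$, with $\varphi$ smooth and convex
and $\varphi(X_0)=0$, and then to use the tangent line of $\varphi$ at $X_0$.

Suppose first that $d$ is less than the second number in \eqref{eq:D}.
This forces $n\ge6k$. Let $\gamma>0$ and put
$$
 \tau=2\gamma t,\qquad \kappa=\frac{k-1}n,\qquad
 \nu=\frac{2a\gamma}{n(a+\gamma)},\qquad
 S=\sum_i\frac{\lambda_i}{1+\tau\lambda_i}.
$$
Inequality \eqref{eq:gain} reads $\tr H-aq\ge(1+a/\gamma)(\tr H-S)$, that is,
$\tau S\ge n\nu X$. Therefore
$0<\sum_i(1+\tau\lambda_i)^{-1}=n-\tau S\le n(1-\nu X)$. Apply
Lemma~\ref{lem:roots} to $y_i=1+\tau\lambda_i$. Since $\tr H\ge0$ gives
$\tau q\le2X$, we obtain
$$
 \theta H-\tfrac12\theta^2qI\succeq
 \frac\theta\tau\Bigl(\frac{\nu X-\kappa}{1-\nu X}-\theta X\Bigr)I .
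$$
The bracket is convex for $X<1/\nu$. Choose
$$
 Y=\sqrt{\kappa(1-\kappa)},\qquad \nu X_0=\kappa+Y<1,\qquad
 \theta=\frac\nu{1-2\kappa}.
$$
The bracket vanishes at $X_0$, because
$(\kappa+Y)(1-\kappa-Y)=(1-2\kappa)Y$. As $\gamma\to\infty$ we have
$\nu\to2a/n$, and
$$
 \alpha\longrightarrow
 \frac{2(n-2-d)/n-2\kappa-2Y}{1-2\kappa}-\frac{4k}{n-2k}.
$$
This limit exceeds one exactly when
$d<\frac n2-nY-2k-1-\frac{n+2k}{n-2k}$. That holds, since the last fraction
is at most two. Take $\gamma$ large.

Now suppose that $k=2$ and $d<(n-\sqrt n)/2-7$. Since $d\ge\beta$, we have
$n>36$. Take $\gamma=0$ and $\theta=2a/n$, and let $H^\circ$ be the
trace-free part of $H$. The definition of $\Gamma_2$ and \eqref{eq:gain} give
$$
 H\succeq\Bigl(\frac{\tr H}n-\frac{|H^\circ|}{\sqrt{n(n-1)}}\Bigr)I,\qquad
 q\le\frac{\tr H}a-2t\Bigl(\frac{(\tr H)^2}n+|H^\circ|^2\Bigr).
$$
The terms linear in $\tr H$ cancel in $\theta H-\frac12\theta^2qI$.
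Minimizing over $|H^\circ|$, we get
$$
 \theta H-\tfrac12\theta^2qI\succeq
 \frac1{nt}\Bigl(\theta^2X^2-\frac1{4(n-1)}\Bigr)I .
$$
Choose $2\theta X_0=(n-1)^{-1/2}$. Then $\alpha>1$ exactly when
$$
 d<\frac n2-\frac n{2\sqrt{n-1}}-6-\frac{16}{n-4}.
$$
For $n>36$ the right side exceeds $(n-\sqrt n)/2-7$.
\end{proof}

\subsection{Superposition over scales}
\begin{proof}[Proof of Proposition~\ref{prop:pot}]
If $d<\beta$, take $v=\beta^{-1}\log\int|x-y|^{-2\beta}\dd\mu(y)$ and
$\alpha=2-d/\beta$. The round metrics $-\log(N^{-2}+|x-y|^2)$ are
admissible, so \eqref{eq:super} and monotone convergence show that $v$ is a
supersolution.

Otherwise take the constants of Lemma~\ref{lem:cone} and define
$$
 e^{\beta v^N(x)}=\int_0^\infty\Xi(x,t)\,\dd t,\qquad
 \Xi=e^{\beta\theta w_t(x)}\,t^{\beta\theta X_0}.
$$
By Jensen's inequality and superharmonicity,
\begin{equation}\label{eq:upper}
 e^{w_t}\le(P_tU_N)^{1/a}\le
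 \min\{U_N^{1/a},\,C\mu(\R^n)^{1/a}t^{-1}\}.
\end{equation}
Also $\beta\theta(1-X_0)>1$ by \eqref{eq:alpha}. So the integral converges,
may be differentiated twice, and $\Xi\to0$ as $t\to0$ and as $t\to\infty$.
Now $\partial_t\Xi=-\beta\theta t^{-1}(X-X_0)\Xi$. Hence
\eqref{eq:super} and \eqref{eq:cone} yield
$$
 e^{\beta v^N}A[v^N]\succeq c\int_0^\infty t^{-1}(X-X_0)\,\Xi\,\dd t\ I=0 .
$$
The functions $v^N$ increase with $N$. Their limit $v$ is a supersolution,
locally bounded off the support of $\mu$ by \eqref{eq:upper}.

If $\mu(B(x,r))\ge r^d$ and $N\ge1/r$, then
$$
 u(x+z)\ge(2-d/a)\log(1/r)-2\log(1+|z|/r)-C .
$$
Thus $w_t(x)\ge(2-d/a)\log(1/r)-C$ for $r^2\le t\le2r^2$. Integrating $\Xi$
over this interval gives \eqref{eq:growth}, with $\alpha$ as in
\eqref{eq:alpha}.
\end{proof}

\section{Solvability and removable singularities}\label{sec:rem}

Until the end of Section~\ref{sec:complete}, $\Lambda$ is as in
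Theorem~\ref{thm:criterion}, $v$ is a barrier with exponent $\alpha$, and
$\Omega=\Sph^n\setminus\Lambda$. The background is round unless a chart is
specified, so $F[0]=1/2$.

\subsection{Local estimates}
We use the following theorem of Chen \cite[Theorem~1(a)]{Chen}. Let
$u\in C^4$ solve $f(A[u]+B)=\phi(x,u)>0$ on a geodesic ball, where $B$ is a
smooth tensor and $A[u]+B$ has eigenvalues in $\Gamma_k$. Then
$|\nabla u|+|\nabla^2u|\le C$ on the concentric half ball. The constant
depends only on the radius, the background, $\|B\|_{C^2}$, and a bound for
$\phi$ and its derivatives of order at most two along the graph of $u$.
If also $u$ is bounded and $\phi$ is bounded below by a positive constant,
the equation is uniformly elliptic, and the Evans--Krylov and Schauder
theorems give higher estimates. We call these the \emph{local estimates}.

For positive $\psi\in C^{2,1/2}(\Sph^n)$, the equation $F[u]=\psi e^{-u}$
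has a unique admissible solution $T\psi\in C^{4,1/2}$. Indeed, the maximum
principle gives uniqueness, invertibility of the linearization, and
$2\min\psi\le e^u\le2\max\psi$. The local estimates and the continuity
method give existence. They also show that $T:C^3\to C^3$ is continuous,
and compact on bounded sets of functions with a common positive lower bound.

If $u$ is admissible on $\Sph^n$, then $U=e^{au}$ satisfies
$-\Delta U+a(a+1)U>0$. The weak Harnack inequality gives, for every ball $B$,
\begin{equation}\label{eq:WH}
 \Bigl(\avg_BU^{q}\Bigr)^{1/q}\le C\inf_BU,\qquad q=\frac{n-1}{n-2}.
\end{equation}

\subsection{Limits of smooth approximations}
Fix a smooth $\tau:\R\to\R$ with $0\le\tau'\le1$, $\tau(z)=z$ for $z\le0$,
and $\tau$ constant for $z\ge1$. Set
$$
 h_M(z)=\exp\bigl(2M+2\tau(z-M)\bigr).
$$
This function is bounded, is nondecreasing in $z$ and in $M$, and equals
$e^{2z}$ for $z\le M$. The ratio $e^{-2z}h_M(z)$ is nonincreasing.

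Let $\cL$ be the set of solutions on $\Omega$ that are locally uniform
limits of smooth admissible functions $u_i$ on $\Sph^n$ with
$F[u_i]>h_{M_i}(u_i)$, where $M_i\to\infty$. A solution that is a locally
uniform limit of elements of $\cL$ belongs to $\cL$. By \eqref{eq:WH} with
$B=\Sph^n$, the $u_i$ are uniformly bounded below and $e^{au_i}$ is bounded
in $L^q$. Since $\Lambda$ is null, $e^{au_i}\to e^{au}$ in $L^1$. Moreover
\eqref{eq:WH} holds for $u$, with the infimum over $B\cap\Omega$. For the
same reason, locally uniform convergence in $\cL$ implies $L^1$ convergence
of $e^{au}$.

\subsection{Bounded singularities}
\begin{proposition}\label{prop:rem}
If $u\in\cL$ is bounded near $x_0\in\Lambda$, then $u$ extends to a solution
near $x_0$.
\end{proposition}

\begin{proof}
Choose $M$ with $|u|\le M$ near $x_0$ and $u_i\ge-M$ on $\Sph^n$. Put $h=h_M$,
so that $F[u_i]>h(u_i)$ for large $i$. Let $C_M\ge1$ bound $h$ and $h'$.
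Set $K=16C_M(2M+5)$ and $b(x)=K(x\cdot x_0-1)$. Choose $B=B(x_0,2\rho)$ so
small that on $\overline B$ the barrier is defined, $|u|\le M$,
$-1\le b\le0$, and $b$ is admissible with $F[b]\ge K$. After adding a
constant, $v\ge0$ there. Let $\omega\in C^\infty(\Sph^n)$ satisfy
$A[\omega]=0$ and $|\omega|\le1$ on $\overline B$.

\emph{Step 1.} We construct smooth admissible functions $\tilde u_i\le u_i$
on $\Sph^n$ with
\begin{equation}\label{eq:tilde}
 \begin{gathered}
 F[\tilde u_i]\ge h(\tilde u_i),\quad\text{with equality on }B(x_0,\rho),\\
 \tilde u_i\ge u_i-1/i\quad\text{on }\partial B .
 \end{gathered}
\end{equation}
Fix $i$. Let $\xi\ge0$ be smooth, vanish exactly on
$\overline{B(x_0,\rho)}$, and satisfy $F[u_i]>h(u_i)+\xi$. For $L\ge1$ and
$0\le s\le1$ consider
$$
 F[\tilde u]=\phi_s(x,\tilde u):=s\bigl(h(\tilde u)+\xi e^{L(u_i-\tilde u)}\bigr)
 +\tfrac12(1-s)F[u_i]e^{u_i-\tilde u}.
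$$
No admissible solution touches $u_i$ from below, since
$\phi_s(x,u_i)<F[u_i]$. If one touches $\omega-C_i$ from above, then
$A[\omega]\succeq A[\tilde u]$ at the contact point. This point lies outside
$B$, and $F[\tilde u]$ is bounded there. That is impossible for a large
$C_i$ independent of $L$ and $s$. By the local estimates, the degree of
$\tilde u-T(e^{\tilde u}\phi_s(x,\tilde u))$ on the part of
$\{\omega-C_i<\tilde u<u_i\}$ in a large $C^3$ ball is independent of $s$.
At $s=0$ the compact map is the constant $u_i-\log2$. So there is a
solution $\tilde u$ for $s=1$.

Let $x_1\in\partial B$. For a large $K_i$ independent of $L$ and $x_1$, the
minimum of $\tilde u-u_i+K_i(1-x\cdot x_1)$ is attained within distance
$\rho/2$ of $x_1$. At that point $F[\tilde u]$ is bounded above and $\xi$ is
bounded below, independently of $L$. Thus $(u_i-\tilde u)(x_1)\le C_i'/L$.
Taking $L$ large gives \eqref{eq:tilde}. The function $\tilde u_i-\omega$ has
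no local minimum in $B$, so $\tilde u_i\ge-M-3$ on $\overline B$.

\emph{Step 2.} We show that the number
$$
 m=\sup_G\limsup_{i\to\infty}\max_G(u-\tilde u_i)^+\le2M+3
$$
is zero, where $G$ runs over the compact subsets of
$\overline B\setminus\Lambda$. For small $\varsigma>0$ put
$t=4C_M(m+\varsigma)/K\le1/4$ and
$$
 \Psi_i=u-(1-t-\varsigma)\tilde u_i-tb-\varsigma v .
$$
Since $v\to\infty$ at $\Lambda$ and $\tilde u_i\le u_i\to u$, the function
$\Psi_i$ attains its maximum over $\overline B\setminus\Lambda$ at a point
$x_i$ of a compact set independent of $i$. If $x_i\in B$, then
$(u-(1-t-\varsigma)\tilde u_i-tb)/\varsigma$, shifted by a constant, touches
$v$ from below. Concavity then gives
$h(u)=F[u]\ge(1-t-\varsigma)h(\tilde u_i)+tK$ at $x_i$. Hence
$tK\le C_M(m+\varsigma+t)+o(1)$, which is false for large $i$.

So $x_i\in\partial B$, and \eqref{eq:tilde} gives
$\Psi_i\le(t+\varsigma)(M+2)+o(1)$. On each $G$ it follows that
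$$
 u-\tilde u_i\le(t+\varsigma)(2M+5)+\varsigma\sup_Gv+o(1).
$$
Let $i\to\infty$ and then $\varsigma\to0$. We get $m\le m/4$, so $m=0$.

\emph{Step 3.} Now $\tilde u_i\to u$ on $B\setminus\Lambda$. On $B(x_0,\rho)$
we have $F[\tilde u_i]=h(\tilde u_i)$, and $h$ has bounded derivatives. The
local estimates bound $\nabla\tilde u_i$, hence $\tilde u_i$, and then all
higher derivatives near $x_0$. A limit is the required extension.
\end{proof}

For $u\in\cL$, let $Z(u)\subset\Lambda$ be the set of points near which $u$
is unbounded. From now on we regard $u$ as a solution on
$\Sph^n\setminus Z(u)$.

\section{Estimates near the singular points}\label{sec:est}

\subsection{A gradient estimate}
We use moving spheres, as in \cite{LL03,LL05}.

\begin{lemma}\label{lem:grad}
Assume one of the following.
\begin{enumerate}
\item[(a)] The function $u$ is smooth and admissible on $\Sph^n$, and
$F[u]\ge h(u)$ with equality off a closed set $Z$. Here
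$h(z)=\lambda h_M(z)+\epsilon e^{-z}$, with $\lambda\ge0$ and $\epsilon>0$.
\item[(b)] We have $u\in\cL$, and $Z=Z(u)$ is finite and nonempty.
\end{enumerate}
Then
\begin{equation}\label{eq:grad}
 |\nabla u(x)|\le3/\min\{1,\dist(x,Z)\}\qquad(x\notin Z).
\end{equation}
\end{lemma}

\begin{proof}
In case (b) put $h(z)=e^{2z}$. Let $x_1\notin Z$ and
$0<r<r_1=\min\{1,\dist(x_1,Z)\}$. Let $\iota$ be the inversion in
$\partial B(x_1,r)$. Write $\iota^*g_0=J^2g_0$, and put
$u_r=u\circ\iota+\log J$ outside $B(x_1,r)$. There $u_r$ is smooth and
admissible, and $J<1$ in the open exterior. Since $e^{-2z}h(z)$ is
nonincreasing,
$$
 F[u_r]=J^2h(u\circ\iota)\le h(u_r),
$$
strictly in the open exterior in case (a).

For small $r$ we have $u_r\le u$. Near $x_1$ this holds because, in a
stereographic chart centered at $x_1$, the function $u+\log|x|$ increases
along rays. Away from $x_1$ it holds because $u$ is bounded below and
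$u_r\to-\infty$ as $r\to0$.

Suppose that $z=u-u_r\ge0$ for some $r<r_1$. Let $\mathcal P$ be the
linearization of $F$ at $u_r$. It has smooth coefficients and the
ellipticity sign of $-\Delta$. By concavity,
$\mathcal Pz\ge F[u]-F[u_r]\ge h(u)-h(u_r)$. The last expression is at least
$-Cz$ in case (a), and is nonnegative in case (b). Also $z\not\equiv0$: in
(a) because of the strict inequality, and in (b) because $u$ is unbounded.
By the strong maximum principle and Hopf's lemma, $z>0$ in the open exterior
and $\partial_\nu z>0$ on the sphere. In (b), $z$ has a positive lower limit
at the points of $Z$, because points are polar for $\mathcal P$. Hence
$u_{r'}\le u$ for $r'$ near $r$.

Thus $u_r\le u$ for all $r<r_1$. On $\partial B(x_1,r)$ this gives
$\partial_\nu u\ge-\cot r$. Apply it to all balls of radius
$\frac13\min\{1,\dist(x,Z)\}$ with $x$ on their boundary.
\end{proof}

Put
$$
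 \cM(u)=\int_{\Sph^n}e^{au},\qquad
 \Theta(u;y,s)=s^a\avg_{B(y,s)}e^{au}.
$$
Assume \eqref{eq:grad}, and let $\varrho\le1$ and $\dist(x,Z)\ge\varrho/2$.
Then $u$ has bounded oscillation on $B(x,\varrho/4)$. So for every $y$ with
$\dist(x,y)\le\varrho$,
\begin{equation}\label{eq:point}
 e^{au(x)}\le C\varrho^{-n}\cM(u),\qquad
 e^{au(x)}\le C\varrho^{-a}\Theta(u;y,2\varrho).
\end{equation}
In case (b), \eqref{eq:point} and \eqref{eq:WH} show that $u\to+\infty$ at
every point of $Z(u)$.

\subsection{Comparison with the barrier}
Equation \eqref{eq:main} has no comparison principle. The next lemma
recovers one for solutions that drop by a definite amount within a short
distance of every point where they are large. The proof doubles the
variables, in the manner of \cite{IL}.

\begin{lemma}\label{lem:comp}
Let $0<\theta<1$. There are $\delta,C>0$, depending only on $n,k,\theta$,
with the following property. Let $u:\R^n\to(-\infty,\infty]$ be continuous,
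and a solution where it is finite. Let $B=B(0,\rho)$, let $v\ge0$ be a
supersolution near $\overline B$, and let $G$ be an open set containing
$\overline B\cap\{u=\infty\}$. Suppose that, for some $M$,
\begin{enumerate}
\item[(i)] $u\le\theta v+M$ on $B\cap\partial G$;
\item[(ii)] if $x\in B\setminus G$ and $u(x)>M$, there is $y$ with
$|x-y|\le\delta e^{-u(x)}$ and $u(y)\le u(x)-1$.
\end{enumerate}
Then $u\le\theta v+\max\{M,\log(C/\rho)\}+2$ on $B(0,\rho/2)\setminus G$.
\end{lemma}

\begin{proof}
With $c_0$ from \eqref{eq:Q}, set
$$
 c=c_0/2,\qquad \epsilon=c_0(1-\theta)/8,\qquad K^2=6/c,\qquad
 \delta=\epsilon(1-e^{-c})/(2K).
$$
Let $\psi(x)=-\log(1-|x|^2/\rho^2)$. For $x\in B\setminus G$ and $y\in\R^n$
define
$$
 \Psi(x,y)=u(x)-\theta v(x)-\psi(x)-\epsilon e^{c(u(y)-u(x))}-K|x-y|e^{u(x)}.
$$
Unless $v\equiv\infty$ on $B\setminus G$, this attains a maximum $\Psi_*$ at
some $(x,y)$. By comparison with the diagonal, it suffices to show that
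$\Psi_*>M$ implies $\Psi_*\le\log(C/\rho)$.

If $\Psi_*>M$, then $x\notin\partial G$ by (i). By (ii) and the choice of
$\delta$, we have $y\ne x$. Put
$$
 t=K|x-y|e^{u(x)},\qquad E=c\epsilon e^{c(u(y)-u(x))},\qquad
 p=\dd u(x),\qquad q=\dd u(y).
$$
From $\Psi(x,y)\ge\Psi(x,x)$ we get $t\le\epsilon$ and $E\le\epsilon$.
Differentiation in $y$ gives
\begin{equation}\label{eq:first}
 E|q|=Ke^{u(x)}.
\end{equation}

Now move $x$ and $y$ together. With $\tilde u=u(\cdot+y-x)$, the function
$$
 \phi=\theta^{-1}\bigl(u-\psi-\epsilon e^{c(\tilde u-u)}-K|x-y|e^u-\Psi_*\bigr)
$$
touches $v$ from below at $x$. Put $m=1+E-t\le2$,
$\omega=1-\theta-t\ge(1-\theta)/2$ and $\xi=\dd\psi/\omega$. Then
$m=\theta+E+\omega$, and at $x$,
\begin{gather*}
 mp=\theta\,\dd\phi+Eq+\omega\xi,\\
 m\nabla^2u=\theta\nabla^2\phi+E\nabla^2\tilde u+\nabla^2\psi
 +cE(q-p)\otimes(q-p)+t\,p\otimes p .
\end{gather*}
Expanding $Q$ about the mean $p$, as in \eqref{eq:super}, we find
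\begin{align*}
 mA[u]={}&\theta A[\phi]+EA[\tilde u]-\nabla^2\psi-\omega Q(\xi)\\
 &+\theta Q(\dd\phi-p)+EQ(q-p)+\omega Q(\xi-p)\\
 &-cE(q-p)\otimes(q-p)-t\,p\otimes p .
\end{align*}
Here $A[\phi]\succeq0$, $A[\tilde u]\succeq0$, and
$|\nabla^2\psi|+|\xi|^2\le C\rho^{-2}e^{2\psi}$. Also
$c_0\omega|\xi-p|^2\ge2\epsilon|p|^2-|\xi|^2$. By \eqref{eq:Q},
\begin{align*}
 mF[u]&\ge cE|q-p|^2+\epsilon|p|^2-C\rho^{-2}e^{2\psi}\\
 &\ge\tfrac12cE|q|^2-C\rho^{-2}e^{2\psi}
 \ge3e^{2u}-C\rho^{-2}e^{2\psi}.
\end{align*}
The last step uses \eqref{eq:first} and $E\le1$. Since $mF[u]\le2e^{2u}$, we
conclude that $\Psi_*\le u(x)-\psi(x)\le\log(C/\rho)$.
\end{proof}

\section{The constrained problem}\label{sec:deg}

\subsection{The first two constraints}
After a conformal map, $\Lambda$ contains antipodal points $y_\pm$. Fix
$\theta\in(1/\alpha,1)$, and take $\delta$ from Lemma~\ref{lem:comp}.
A \emph{constraint} is a triple $b=(y_b,r_b,R_b)$ with $y_b\in\Lambda$ and
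$0<r_b<R_b$. Its value on $u$ is
$$
 \ell_b(u)=\max_{r_b\le s\le R_b}\Theta(u;y_b,s).
$$
This is continuous under $L^1$ convergence of $e^{au}$. Let $\cB_0$ consist
of the two constraints $(y_\pm,r_0,2)$.

We choose a small $\eta>0$, then $m_0$, then $r_0$. The finitely many
smallness conditions on $\eta$ below depend only on $n,k,\theta$.

Every solution on all of $\Sph^n$ has constant sectional curvature
\cite{V,LL05}, so that $e^{-u}$ is the restriction of an affine function on
$\R^{n+1}$. Then $\max e^{-u}\le e^{-u(y_+)}+e^{-u(y_-)}$. If
$\ell_b(u)\ge\eta$ for both $b\in\cB_0$, then \eqref{eq:WH} gives
$e^{au(y_\pm)}\ge c\eta$. Hence $\cM(u)\ge c'\eta$, with $c'$ independent of
$r_0$. Fix $0<m_0<\min\{1,c'\}\eta$. Thus
\begin{equation}\label{eq:nobubble}
 \begin{gathered}
 \text{no solution $u$ on $\Sph^n$ has }\cM(u)=m_0\\
 \text{and $\ell_b(u)\ge\eta$ for both }b\in\cB_0 .
 \end{gathered}
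\end{equation}

\begin{lemma}\label{lem:base}
There are $r_0,\epsilon_0>0$ with the following property. Let
$Y\subset\{y_+,y_-\}$, and let $Z$ be a closed set within distance $r_0/2$ of
$Y$; both may be empty. Let $u$ be admissible off $Z$ and satisfy
\eqref{eq:WH}, \eqref{eq:grad} and $F[u]\le e^{2u}+\epsilon_0e^{-u}$ there.
If $\ell_b(u)\le\eta$ for the constraints of $\cB_0$ centered in $Y$, then
$\cM(u)\ne m_0$.
\end{lemma}

\begin{proof}
Let $s(x)=\sin\dist(x,y_+)$. The function $-\log s$ gives the cylinder
metric, which is admissible because $\mathbf e_0\in\Gamma_k$. Hence, for a
fixed $\gamma>1$ close to one, $\phi=-\gamma\log s$ is admissible and
$F[\phi]\ge cs^{-2}$.

Suppose that $\cM(u)=m_0$, and let $D=\{\dist(\cdot,Y)\ge r_0\}$. By
\eqref{eq:point}, $e^u\le C\eta^{1/a}/s$ on $D$. By \eqref{eq:WH},
$e^{au}\ge cm_0$. Thus $F[u]<F[\phi]$ on $D\setminus\{y_\pm\}$ if $\eta$, and
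then $\epsilon_0$, are small. So the maximum of $u-\phi$ over $D$ is attained
on $\partial D$, which must be nonempty. On the equator this gives
$e^u\le Cr_0^{\gamma-1}$. For small $r_0$ this contradicts $e^{au}\ge cm_0$.
\end{proof}

\subsection{The induction}
Given finite families $\cB_0,\dots,\cB_N$ of constraints, call $u\in\cL$ an
\emph{$N$-obstruction} if
\begin{enumerate}
\item $\cM(u)=m_0$, and $\ell_b(u)\ge\eta$ for $b\in\cB_0$;
\item every point of $Z(u)$ is the center of some
$b\in\cB_0\cup\dots\cup\cB_N$ with $\ell_b(u)\le\eta$.
\end{enumerate}
By \eqref{eq:nobubble}, an obstruction has $Z(u)\neq\varnothing$, so
Lemma~\ref{lem:grad}(b) applies to it. By Lemma~\ref{lem:base}, there is no
$0$-obstruction.

\begin{proposition}\label{prop:levels}
There are finite families $\cB_j$, $j\ge1$, such that $R_b=2^{-j}$ for
$b\in\cB_j$, the balls $B(y_b,3r_b)$ with $b\in\cB_j$ cover $\Lambda$, and
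there is no $N$-obstruction for any $N$.
\end{proposition}

\begin{proof}
Suppose that $\cB_0,\dots,\cB_N$ admit no $N$-obstruction, and put
$R=2^{-N-1}$. For each $i$, compactness and the Vitali lemma give finitely
many disjoint balls $B(y_b,r_b)$, centered in $\Lambda$, that satisfy
\eqref{eq:barrier} and $r_b<\min\{R,1/i\}$, and whose triples cover
$\Lambda$. They define a candidate for $\cB_{N+1}$. Assume that every
candidate admits an $(N+1)$-obstruction $u^i$.

By \eqref{eq:point}, \eqref{eq:WH} and the local estimates, a subsequence
converges smoothly on $\Omega$ to some $u\in\cL$ satisfying (1). We may assume
that the set of old constraints with $\ell_b(u^i)\le\eta$ does not depend on
$i$. Let $Z'$ be the set of their centers. These constraints satisfy
$\ell_b(u)\le\eta$. We will show that $u$ is bounded near every
$x_0\in\Lambda\setminus Z'$. Then $u$ is an $N$-obstruction, a contradiction.

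Choose $\rho\le R/4$ so that $\overline{B(x_0,3\rho)}$ misses $Z'$ and lies in
the domain of $v$. Every point of $Z(u^i)\setminus Z'$ is the center of a new
constraint $b$ with $\ell_b(u^i)\le\eta$. Let $G_i$ be the union of the
corresponding balls $B(y_b,r_b/2)$. We check the hypotheses of
Lemma~\ref{lem:comp}, first in the round metric.

Let $x\in B(x_0,\rho)$ lie on the boundary of one of these balls. For large
$i$, disjointness gives $\dist(x,Z(u^i))=r_b/2$. So \eqref{eq:point} and
\eqref{eq:barrier} give
\begin{equation}\label{eq:bdry}
 u^i(x)\le\log(C/r_b),\qquad v(x)\ge\alpha\log(1/r_b).
\end{equation}

Next let $x\in B(x_0,\rho)\setminus G_i$ with $u^i(x)>M$. Put
$\varrho=\dist(x,Z(u^i))$ and $s=\frac14\delta e^{-u^i(x)}$. If $M$ is large,
independently of $i$, then $s<\rho$, and $\varrho<\rho$ by the first
inequality in \eqref{eq:point}. So a nearest singular point is the center of
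a new constraint $b$ with $\ell_b(u^i)\le\eta$ and $r_b\le2\varrho\le R$. The
second inequality in \eqref{eq:point} gives
$e^{au^i(x)}\le C\eta\varrho^{-a}$. Hence $s\ge2\varrho$ if $\eta$ is small.
Then $\Theta(u^i;y_b,s)\le\eta$, so some $y\in B(y_b,s)$ satisfies
$$
 e^{au^i(y)}\le\eta s^{-a}=\eta(4/\delta)^ae^{au^i(x)}.
$$
For small $\eta$ we obtain
\begin{equation}\label{eq:drop}
 u^i(y)\le u^i(x)-2,\qquad \dist(x,y)\le\tfrac12\delta e^{-u^i(x)}.
\end{equation}

Pass to the stereographic chart centered at $x_0$ and isometric at $x_0$. On
$B(x_0,1)$ this multiplies distances by a factor between $1$ and $2$, and
decreases $u^i$ and $v$ by an amount between $0$ and $1$. Thus \eqref{eq:drop}
gives (ii) of Lemma~\ref{lem:comp}. Fix $L$ and use the supersolution $v_L$
from \eqref{eq:vL}. Since $\theta\alpha>1$ and $r_b<1/i$, \eqref{eq:bdry}
gives (i) for large $i$. Hence $u^i\le\theta v_L+C'$ on a fixed neighborhood of
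$x_0$ outside $G_i$, with $C'$ independent of $i$ and $L$. Let $i\to\infty$
and then $L\to\infty$. We get $u\le C'$ at the points of $\Omega$ near $x_0$.
\end{proof}

\subsection{The degree argument}
\begin{proposition}\label{prop:degree}
Fix $N$ and put $\cB=\cB_0\cup\dots\cup\cB_N$. For every sufficiently small
$\epsilon>0$ there is a smooth admissible $u$ on $\Sph^n$ such that
$\cM(u)<m_0$, $\ell_b(u)\ge\eta$ for all $b\in\cB$, and
$$
 F[u]\ge h_{1/\epsilon}(u)+\epsilon e^{-u},
$$
with equality off the closed $\epsilon$-neighborhood of $\Lambda$.
\end{proposition}

\begin{proof}
Write $h=h_{1/\epsilon}$. Choose smooth functions $\chi_b\ge0$, not
identically zero, supported in $B(y_b,\epsilon)$. For $\lambda\in[0,1]$ and
$\eta_b\in[0,\eta]$, define a compact map of $C^3(\Sph^n)\times\R^{\cB}$ by
$$
 (u,t)\longmapsto\Bigl(
 T\bigl(\epsilon+\lambda e^u(h(u)+\textstyle\sum_bt_b^+\chi_b)\bigr),\
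 \bigl(\lambda(t_b+\eta_b-\ell_b(u))^+\bigr)_b\Bigr).
$$
We move the parameters along three segments.
\begin{enumerate}
\item[(I)] All $\eta_b$ are zero, and $\lambda$ goes from $0$ to $1$.
\item[(II)] The $\eta_b$ with $b\in\cB_0$ go from $0$ to $\eta$.
\item[(III)] The remaining $\eta_b$ go from $0$ to $\eta$.
\end{enumerate}
At a fixed point, $u$ is smooth and admissible, $t_b\ge0$, and
\begin{equation}\label{eq:fixed}
 F[u]=\lambda h(u)+\epsilon e^{-u}+\lambda\sum_bt_b\chi_b .
\end{equation}
Since $\ell_b>0$, we have $t_b=0$ whenever $\eta_b=0$. On (II) and (III),
\begin{equation}\label{eq:compl}
 \ell_b(u)\ge\eta_b,\qquad t_b>0\ \Longrightarrow\ \ell_b(u)=\eta_b .
\end{equation}
Lemma~\ref{lem:grad}(a) applies, with $Z$ the union of the supports of those
$\chi_b$ for which $t_b>0$.

For fixed $\epsilon$, the fixed points with $\cM(u)\le m_0$ form a bounded
set. Indeed, at a minimum of $u$ we have $\epsilon e^{-u}\le F[u]\le1/2$.
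Also $\int F[u]\le\frac1n\int\tr A[u]\le\frac12|\Sph^n|$, which bounds $t$.
Since $h$ has bounded derivatives, the local estimates bound $\nabla u$. The
bound on $\cM(u)$ then bounds $u$, and the higher estimates follow.

For small $\epsilon$, no fixed point has $\cM(u)=m_0$. On (I) and (II) this
follows from Lemma~\ref{lem:base} and \eqref{eq:compl}. Suppose that it fails
on (III) along a sequence $\epsilon\to0$. We may assume that the set of $b$
with $t_b>0$ is fixed. By \eqref{eq:point}, \eqref{eq:WH} and the local
estimates, a subsequence converges smoothly away from the centers of these
constraints. The limit belongs to $\cL$, and by \eqref{eq:compl} it is an
$N$-obstruction. This contradicts Proposition~\ref{prop:levels}.

So the Leray--Schauder degree on the part of $\{\cM(u)<m_0\}$ in a large ball
is constant along the path. At $\lambda=0$ the map is the constant
$(\log2\epsilon,0)$, which lies in this set for small $\epsilon$. The degree
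is therefore one. A fixed point at the end of (III) has the required
properties.
\end{proof}

\section{Passage to a complete limit}\label{sec:lim}

\subsection{Completeness}\label{sec:complete}
\begin{proof}[Proof of Theorem~\ref{thm:criterion}]
Let $u_N$ be given by Proposition~\ref{prop:degree}, with $\epsilon_N\to0$.
The constraints in $\cB_0$ bound $\cM(u_N)$ below, so \eqref{eq:WH} bounds
$u_N$ below. By \eqref{eq:point} and the local estimates, a subsequence
converges smoothly on $\Omega$ to some $u\in\cL$. It satisfies
$\ell_b(u)\ge\eta$ for every $b\in\bigcup_j\cB_j$.

Let $y\in\Lambda$ and $j\ge1$. Choose $b\in\cB_j$ with $y\in B(y_b,3r_b)$, and
$s_j\in[r_b,2^{-j}]$ with $\Theta(u;y_b,s_j)\ge\eta$. Apply \eqref{eq:WH} on
$B(y_b,5s_j)$. This gives
$$
 e^u\ge c\eta^{1/a}/s_j\quad\text{on }B(y,2s_j)\cap\Omega,
$$
with $c$ independent of $j$. Suppose that a curve leaves every compact subset
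of $\Omega$ and has finite length for $e^{2u}g_0$. Since $u$ is bounded below,
the curve converges to some $y\in\Lambda$. For large $j$, its part after the
last crossing of $\partial B(y,2s_j)$ has length at least $2c\eta^{1/a}$. But
$s_j\to0$, so the lengths of these tails tend to zero. This contradiction
proves completeness.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Choose $\dim_{\mathrm H}\Lambda<d<D_{n,k}$ and a stereographic pole outside
$\Lambda$. There are balls $B(y_j,r_j)$, with $y_j\in\Lambda$ and $r_j\le1/2$,
such that $\sum_jr_j^d<\infty$ and every point of $\Lambda$ lies in infinitely
many of them. Apply Proposition~\ref{prop:pot} to
$\mu=\sum_j(2r_j)^d\delta_{y_j}$. If $y\in B(y_j,r_j)$ and $x\in B(y,r_j)$,
then $\mu(B(x,2r_j))\ge(2r_j)^d$. Thus $v$ is a barrier, for any exponent
between $1$ and $\alpha$. Now use Theorem~\ref{thm:criterion}.
\end{proof}

\subsection{Optimality}\label{sec:opt}
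\begin{lemma}\label{lem:obstruct}
Let $n\ge4k$, $m\le n/2$ and $\mathbf e_m\notin\overline\Gamma_k$. The
complement of a round $m$-sphere carries no complete admissible conformal
metric.
\end{lemma}

\begin{proof}
Use the background $\mathbb H^{m+1}\times\Sph^{n-m-1}$, with Schouten tensor
$A_0$. There is a linear functional $\mathcal T$ that is nonnegative on
$\{S\succeq0\}$ and has $\mathcal T(A_0)=-c<0$. After averaging over
$O(m+1)\times O(n-m-1)$, it is $t_1$ times the trace on the first factor plus
$t_2$ times the trace on the second. Here $t_2\ge0$ and $t_1>0$.

Let $\phi$ be admissible. Since $\beta\ge1$, \eqref{eq:Q} gives
$\mathcal T(\nabla^2e^\phi)\le-ce^\phi$. Let $\Phi(r)$ be the average of
$e^\phi$ over the set at hyperbolic distance $r$ from a fixed fiber. Then
$$
 t_1(\Phi''+m\coth r\,\Phi')\le-c\Phi,\qquad\text{so that }\Phi'\le0 .
$$
Integrate from $1$ to $R$, and let $R\to\infty$ along a sequence with
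$\Phi'(R)\to0$. We obtain $c\int_1^\infty\Phi\le2mt_1\Phi(1)$. So some radial
ray has finite length.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:sharp}]
The lower bounds follow from Theorem~\ref{thm:main}. The numbers
$\sigma_j=\sigma_j(\mathbf e_m)$ are the coefficients of
$(1+z)^{n-m-1}(1-z)^{m+1}$. Differentiating this polynomial gives
$$
 (n-2m-2)\sigma_j=(j+1)\sigma_{j+1}+(n-j+1)\sigma_{j-1}.
$$
Let $\zeta\le n$ be the largest eigenvalue of the symmetric tridiagonal
$k\times k$ matrix with zero diagonal and off-diagonal entries
$\sqrt{j(n-j+1)}$, $1\le j<k$. This matrix is similar to the nonnegative
matrix of the recurrence for $0\le j<k$. If $\sigma_0,\dots,\sigma_k\ge0$,
pairing the recurrence with a positive left eigenvector gives
$n-2m-2\ge\zeta$. So $m=\lfloor(n-\zeta)/2\rfloor$ has
$\mathbf e_m\notin\overline\Gamma_k$, and in particular $m\ge1$.
Lemma~\ref{lem:obstruct} gives $d_k(n)\le(n-\zeta)/2$.

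For $k=2$ we have $\zeta=\sqrt n$. In general, restricting the matrix to its
last $l$ coordinates gives
$\zeta\ge2\sqrt{(k-l)(n-k)}\cos(\pi/(l+1))$. Take $l=\lceil k^{1/3}\rceil$.
\end{proof}

For the same $m$, a closed quotient of $\mathbb H^{m+1}$ times $\Sph^{n-m-1}$
has limit set $\Sph^m$. It has no admissible conformal metric, as one sees at
a minimum of the conformal factor. So the upper bounds also apply in the
setting of Theorem~\ref{thm:closed}.

\subsection{Closed manifolds}
\begin{proof}[Proof of Theorem~\ref{thm:closed}]
Choose $\dim_{\mathrm H}\Lambda<d<D_{n,k}$ and a pole in
$\Omega=\Sph^n\setminus\Lambda$. Write $\varrho=\dist(\cdot,\Lambda)$. The
Patterson--Sullivan measure satisfies $\mu(B(y,r))\ge cr^d$ for $y\in\Lambda$
and $r\le1$ \cite{Sul}. Apply Proposition~\ref{prop:pot} to a multiple of
$\mu$, and form $v_0$ as in \eqref{eq:vL}. Express $v_0$ in the round
background and multiply it by $1-\varsigma$, with $\varsigma>0$ small. The
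result $v'$ tends to $+\infty$ at the pole, is locally bounded on the rest of
$\Omega$, and satisfies $v'\ge\alpha'\log(1/\varrho)-C$ with $\alpha'>1$. By
concavity, every function touching $v'$ from below has
$A\succeq\frac\varsigma2g_0$.

Fix a metric $\hat g$ in the conformal class of $M=\Omega/G$, and write its
lift as $e^{2\hat u}g_0$. The distortion estimate for M\"obius maps on a
compact fundamental set gives $\hat u\le\log(C/\varrho)$. Hence
$v'-\hat u\to\infty$ at $\Lambda$ and at the pole.

We use a continuity method of the type in \cite{GV}, with background $\hat g$.
Take $s_0$ so large that $A_{\hat g}+s_0\hat g$ is positive definite, and put
$\psi=f(A_{\hat g}+s_0\hat g)$. For $0\le s\le s_0$ consider
$$
 f(A[u]+s\hat g)=\psi e^{-u}\quad\text{on }M,
$$
with the eigenvalues of $A[u]+s\hat g$ in $\Gamma_k$. For $s=s_0$, $u=0$ is a
solution. The linearization is always invertible. Evaluating at a minimum
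gives $u\ge0$, so the local estimates bound $\nabla u$ and the oscillation of
$u$. Thus $v'-\hat u-u$ attains its minimum on a fixed compact subset of
$\Omega$. At that point $A[u]\succeq\frac\varsigma2g_0$, so $\psi e^{-u}\ge c$.
This bounds $u$ above. The higher estimates follow, and the path reaches $s=0$.

So $M$ has an admissible conformal metric. A closed locally conformally flat
manifold with an admissible metric has a conformal $\sigma_k$-Yamabe metric,
by the theorem of Guan and Wang \cite{GW} and of Li and Li \cite{LL03}.
\end{proof}

\begin{thebibliography}{99}
\bibitem{CHanY} S.-Y. A. Chang, Z.-C. Han and P. Yang, \emph{Classification of
singular radial solutions to the $\sigma_k$ Yamabe equation on annular
domains}, J. Differential Equations 216 (2005).
\bibitem{CHY} S.-Y. A. Chang, F. Hang and P. Yang, \emph{On a class of locally
conformally flat manifolds}, Int. Math. Res. Not. (2004).
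\bibitem{Chen} S. S. Chen, \emph{Local estimates for some fully nonlinear
elliptic equations}, Int. Math. Res. Not. (2005); arXiv:math/0510652.
\bibitem{EG} M. F. Espinal and M. d. M. Gonz\'alez, preprint on the
$\sigma_2$-Yamabe problem with singularities along a submanifold.
\bibitem{Gon} M. d. M. Gonz\'alez, \emph{Singular sets of a class of locally
conformally flat manifolds}, Duke Math. J. 129 (2005).
\bibitem{GM} M. d. M. Gonz\'alez and L. Mazzieri, \emph{Singularities for a
fully non-linear elliptic equation in conformal geometry}, Bull. Inst. Math.
Acad. Sin. (N.S.) 9 (2014).
\bibitem{GLW} P. Guan, C.-S. Lin and G. Wang, \emph{Schouten tensor and some
topological properties}, Comm. Anal. Geom. 13 (2005).
\bibitem{GW} P. Guan and G. Wang, \emph{A fully nonlinear conformal flow on
locally conformally flat manifolds}, J. Reine Angew. Math. 557 (2003).
\bibitem{GV} M. Gursky and J. Viaclovsky, \emph{A fully nonlinear equation on
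four-manifolds with positive scalar curvature}, J. Differential Geom. 63 (2003).
\bibitem{IL} H. Ishii and P.-L. Lions, \emph{Viscosity solutions of fully
nonlinear second-order elliptic partial differential equations},
J. Differential Equations 83 (1990).
\bibitem{LL03} A. Li and Y. Y. Li, \emph{On some conformally invariant fully
nonlinear equations}, Comm. Pure Appl. Math. 56 (2003).
\bibitem{LL05} A. Li and Y. Y. Li, \emph{On some conformally invariant fully
nonlinear equations, II. Liouville, Harnack and Yamabe}, Acta Math. 195 (2005).
\bibitem{LLM} J. Li, Y. Liu and X.-N. Ma, \emph{A model-threshold dimension
bound and sharp critical ends for smooth singular sets of constant positive
$\sigma_k$-curvature metrics}, arXiv:2608.16571.
\bibitem{LZ} W. Li and H. Zhang, \emph{Singular Yamabe metrics on complements
of closed sets}, arXiv:2610.21963.
\bibitem{MSS} A. Marcus, D. Spielman and N. Srivastava, \emph{Finite free
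convolutions of polynomials}, Probab. Theory Related Fields 182 (2022).
\bibitem{MP96} R. Mazzeo and F. Pacard, \emph{A construction of singular
solutions for a semilinear elliptic equation using asymptotic analysis},
J. Differential Geom. 44 (1996).
\bibitem{MP03} R. Mazzeo and F. Pacard, \emph{Poincar\'e--Einstein metrics and
the Schouten tensor}, Pacific J. Math. 212 (2003).
\bibitem{MS} L. Mazzieri and A. Segatti, \emph{Constant $\sigma_k$-curvature
metrics with Delaunay type ends}, Adv. Math. 229 (2012).
\bibitem{Nay} S. Nayatani, \emph{Patterson--Sullivan measure and conformally
flat metrics}, Math. Z. 225 (1997).
\bibitem{Schoen} R. Schoen, \emph{The existence of weak solutions with
prescribed singular behavior for a conformally invariant scalar equation},
Comm. Pure Appl. Math. 41 (1988).
\bibitem{SY} R. Schoen and S.-T. Yau, \emph{Conformally flat manifolds,
Kleinian groups and scalar curvature}, Invent. Math. 92 (1988).
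\bibitem{SS} A. Silva Santos, \emph{Solutions to the singular $\sigma_2$-Yamabe
problem with isolated singularities}, arXiv:1507.00053.
\bibitem{Sul} D. Sullivan, \emph{The density at infinity of a discrete group of
hyperbolic motions}, Publ. Math. IH\'ES 50 (1979).
\bibitem{V} J. Viaclovsky, \emph{Conformal geometry, contact geometry, and the
calculus of variations}, Duke Math. J. 101 (2000).
\bibitem{Yau} S.-T. Yau, \emph{Problem section}, in Seminar on Differential
Geometry, Ann. of Math. Stud. 102, Princeton, 1982.
\end{thebibliography}
\end{document}
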